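\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\Oh{\mathcal{O}}
\DeclareMathOperator\tw{tw}
\DeclareMathOperator\eg{eg}
\DeclareMathOperator\vol{vol}
\let\leq\leqslant
\let\geq\geqslant
\newcommand\step[1]{\medskip\noindent\emph{#1}\ }

\begin{document}

\title[Planar minors of small treewidth]{Almost tight bound for the Erd\H{o}s-P\'osa property of planar minors of small treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a planar graph on $t$ vertices whose treewidth is bounded, or more generally is $t^{o(1)}$.
We prove that every graph of treewidth at least $t^{1+o(1)}$ has an $H$ minor.
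Consequently, if $H$ is connected, then every graph has either $k$ vertex-disjoint $H$ minors or a set of $(tk)^{1+o(1)}$ vertices meeting all its $H$ minors.
The exponent $1$ is best possible in both results.
Bounds of this order were known for trees, cycles and a few other special families.
They cannot be obtained by placing $H$ in a grid and applying the Grid Minor Theorem, since that route gives at best a quadratic bound.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Erd\H{o}s and P\'osa~\cite{EP} from 1965 states that, in a graph without $k$ vertex-disjoint cycles, some $\Oh(k\log k)$ vertices meet every cycle.
Robertson and Seymour~\cite{GM5} extended this to minors.
For each planar graph $H$ there is a function $f_H$ such that, in a graph without $k$ vertex-disjoint $H$ minors, some $f_H(k)$ vertices meet every $H$ minor.

For fixed $H$, the growth of the least such function is understood.
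Improving on Chekuri and Chuzhoy~\cite{CC13}, Cames van Batenburg, Huynh, Joret, and Raymond~\cite{CHJR} proved that $f_H(k)=\Oh_H(k\log k)$.
For forests, Fiorini, Joret, and Wood~\cite{FJW} proved that $f_H(k)=\Oh_H(k)$.

Much less is known about the dependence on $t=|V(H)|$.
Dujmovi\'c, Joret, Micek, and Morin~\cite{DJMM} showed that $f_H(k)=t(k-1)$ when $H$ is a tree, and Mousset, Noever, \v{S}kori\'c, and Weissenberger~\cite{MNSW} showed that $f_H(k)=\Oh(tk+k\log k)$ when $H$ is a cycle.
In this paper we prove that the bound for trees holds, up to a subpolynomial factor, for all connected planar graphs of small treewidth.
For $n,\tau\geq 2$, let
\[
\omega(n,\tau)\coloneqq(\log n)^{3/4}+\sqrt{\log n\cdot\log\tau}.
\]

\begin{theorem}\label{thm:ep}
There is a constant $C$ with the following property.
Let $t,\tau\geq2$, and let $H$ be a connected planar graph on $t$ vertices with treewidth at most $\tau$.
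Then for every $k\geq1$, every graph has either $k$ vertex-disjoint subgraphs with an $H$ minor, or a set of at most $tk\cdot 2^{C\omega(tk,\tau)}$ vertices whose deletion leaves no $H$ minor.
\end{theorem}

\noindent
The bound is $(tk)^{1+o(1)}$ whenever $\tau=(tk)^{o(1)}$.
The complete graph on $tk-1$ vertices shows that $t(k-1)$ vertices may be needed, so the exponent is optimal.

Theorem~\ref{thm:ep} is a consequence of the following excluded minor theorem, which is our main result.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property.
Let $n,\tau\geq 2$, and let $H$ be a planar graph on $n$ vertices with treewidth at most $\tau$.
Then every graph of treewidth at least $n\cdot 2^{C\omega(n,\tau)}$ has an $H$ minor.
\end{theorem}

\noindent
In particular, treewidth $\Oh_\varepsilon(\tau^{\Oh(1/\varepsilon)}n^{1+\varepsilon})$ suffices for every $\varepsilon\in(0,1]$.
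The theorem covers all outerplanar graphs, series-parallel graphs, Halin graphs and planar $3$-trees, as well as grids and cylinders of width $n^{o(1)}$.
Treewidth $n-1$ is always necessary.
A superlinear bound is necessary already when $H$ is a union of triangles, where the answer is $\Theta(n\log n)$.

Linear bounds are known for forests~\cite{BRST}, cycles~\cite{Bir}, apex-forests~\cite{LS,LY}, and wheels and twisted prisms~\cite{RT,GHOR,LY}.
Joret and Micek~\cite{JM} determined the right order for disjoint unions of cycles.
Quadratic bounds were proved for prisms~\cite{BBR} and for graphs of pathwidth $2$~\cite{RT}.
For planar graphs of bounded treewidth in general, the best bounds we know of come from the Grid Minor Theorem.
Its exponent is $9$ by Chuzhoy and Tan~\cite{CT}, and $6$ by a recent preprint of Hajiaghayi~\cite{Haj}.
No improvement of that exponent can give Theorem~\ref{thm:main} by way of a square grid containing $H$.
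Indeed, $n/3$ nested triangles joined by three paths form a graph of treewidth $3$ that needs a grid of side $\Omega(n)$, and forcing such a grid requires treewidth $\Omega(n^2\log n)$~\cite{RST}.

Unlike the theorem for trees, our bounds are not exact.
We also do not obtain an almost linear bound for planar graphs of polynomially large treewidth, and we leave this open.

The proof has three steps.
First we find, inside a graph of large treewidth, a highly edge-connected network of small grids.
Then we thicken the edges of this network into ordered bundles of paths, which yields a surface on which curves can be drawn with moderate congestion.
Finally we show that this surface has either a large planar part or enough handles, counted with their widths, to hold $H$.
The first two steps do not involve $H$.

\section{Proof}

Logarithms are in base $2$, and we omit harmless rounding.
The letter $C$ denotes a sufficiently large absolute constant, which may change between occurrences.
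Auxiliary graphs may have loops and parallel edges.
The \emph{cutwidth} of a graph is the least $c$ such that, in some vertex ordering, at most $c$ edges leave each initial segment.
An $n$-vertex graph of maximum degree $\Delta$ has cutwidth $\Oh(\Delta(\tw+1)\log n)$.

A vertex set is \emph{node-well-linked} if any two of its subsets of equal size are joined by that many disjoint paths.
The first lemma combines the degree-$3$ sparsifier of Chekuri and Chuzhoy with their strong path-of-sets system of length two.

\begin{lemma}[\cite{CC15,CC16}]\label{lem:cc}
Let $w_0\geq C$.
Every graph of treewidth $w_0$ has a subcubic minor $G$ on at most $N=w_0^5$ vertices that contains the following, for some $w\geq w_0/\log^Cw_0$:
disjoint connected subgraphs $G_1$ and $G_2$, sets $X_i$ of size $w$ that are node-well-linked in $G_i$, and $w$ disjoint $X_1$--$X_2$ paths internally disjoint from $G_1\cup G_2$.
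\end{lemma}

A \emph{$d$-hub} is a minor model of a square grid of side $(2d)^C$, together with $d$ \emph{roots}, one in each of the first $d$ branch sets of the first column.
Consider a graph with at most $2d$ edges drawn in a disc, which meets the boundary in at most $d$ leaves.
Such a graph is a minor of the hub, with these leaves placed at any prescribed roots in the same order.
The next lemma combines the polynomial tangle version of the Grid Minor Theorem~\cite[Section~14]{KTW} with the rooted grid theorem of Marx, Seymour, and Wollan~\cite[(2.1)]{MSW}.

\begin{lemma}[\cite{KTW,MSW}]\label{lem:hub}
Let $\mathcal T$ be a tangle of order at least $(2d)^C$ in a graph, and let $Z$ be a set of $d$ vertices.
If no $(A,B)\in\mathcal T$ of order less than $d$ has $Z\subseteq V(A)$, then the graph contains a $d$-hub with root set $Z$.
\end{lemma}

\begin{lemma}[\cite{Lau}]\label{lem:lau}
If any two vertices of a set $T$ are joined by $26a$ edge-disjoint paths, then there are $a$ edge-disjoint trees each containing $T$.
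\end{lemma}

A weighted graph with at most $N$ vertices and minimum cut $x_0>0$ has at most $N^{\Oh(a)}$ cuts of weight at most $ax_0$, for every $a\geq1$~\cite{KS}.
This gives the following union bound.

\begin{lemma}\label{lem:karger}
In such a graph, suppose that each cut of weight $x$ has an associated bad event of probability $\Oh(e^{-x/m})$, where $m\geq1$.
If $x_0\geq Cm\log N$, then with probability at least $9/10$ no bad event occurs.
\end{lemma}

A \emph{ribbon graph} $R$ is a surface with boundary, built from a disc for each vertex and a band for each edge.
Its \emph{faces} are its boundary components.
Its \emph{Euler genus} $\eg(R)$ is the sum of the Euler genera of its components, with the faces capped.
Deleting an edge lowers $\eg$ by at most $2$.
Deleting an edge that borders two different faces merges them, and changes neither $\eg$ nor the number of components.

We say that $R$ \emph{carries} a graph or ribbon graph $Q$ \emph{with congestion $c$} if $Q$ embeds in the surface $R$ so that:
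\begin{itemize}
\item the vertices of $Q$ lie in discs, and those in a disc $v$ have total degree at most $c\deg(v)$;
\item $Q$ meets each band in at most $c$ parallel passages from end to end.
\end{itemize}
Congestions multiply under composition.
A graph $G$ \emph{realizes} $R$ if every graph without isolated vertices that $R$ carries with congestion $1$ is a minor of $G$.
Twisting a band does not affect this notion.
If $G$ contains disjoint hubs, one for each vertex of $R$, and disjoint paths that join their roots as the edges of $R$ do and otherwise avoid the hubs, then $G$ realizes $R$.

In a \emph{mixed} ribbon graph $R$, each edge is either \emph{thick} or \emph{thin}.
Let $R^\circ$ be the spanning ribbon graph formed by the thick edges.
Each thin edge is attached to faces of $R^\circ$ at its two \emph{feet}.
Let $R[b]$ be obtained by slicing every thick band lengthwise into $b$ parallel bands.
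In an ordinary ribbon graph all edges count as thick.
If such an $R$ carries a graph with congestion $b$, then $R[b]$ carries it with congestion $1$.

We can now state the three steps.

\begin{proposition}\label{prop:network}
Let $G,N,w$ be as in Lemma~\ref{lem:cc}.
Let $C\log N\leq\lambda\leq N$ and $\Theta=2^{C\sqrt{\log N\log\lambda}}$, and suppose that $w\geq\Theta$.
Then $G$ realizes $M[\lambda]$ for a mixed ribbon graph $M$ of maximum degree at most $\Theta$, with at most $N$ vertices and at most $N$ thin edges, whose thin edges form a $\lambda$-edge-connected spanning subgraph.
Moreover, either
\begin{enumerate}
\item[(a)] $M$ has no thick edges and has cutwidth at least $w/\Theta$, or
\item[(b)] $\eg(M^\circ)\geq w/\Theta$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:thicken}
Let $c,y\geq1$.
In the setting of Proposition~\ref{prop:network}, suppose that $\lambda\geq(c\,2^{\sqrt{\log N}})^C$ and $w\geq\lambda\Theta^2y$.
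Then $G$ realizes $R[c]$ for a connected ribbon graph $R$ with $\tw(R)\geq y$ or $\eg(R)\geq y$.
\end{proposition}

\begin{proposition}\label{prop:surface}
Let $H$ be a connected subcubic planar graph with $n\geq2$ vertices and cutwidth at most $c$.
Let $R$ be a connected ribbon graph with $\tw(R)\geq Cn$ or $\eg(R)\geq Cn$.
Then either $H$ is a minor of $R$, or $R$ carries $H$ with congestion $\Oh(c\log^2n)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\geq3$, that $\tau\leq n$ and, after adding bridges, that $H$ is connected.
Draw $H$ in the plane.
Replace each vertex by a path with one vertex for each incident edge, following the rotation.
The result is a connected subcubic planar graph $H'$ with at most $6n$ vertices and with $H$ as a minor.

The carving-width of the medial graph of $H$ is twice the branch-width of $H$~\cite{ST}, so the medial graph has cutwidth $\Oh(\tau\log n)$.
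Identifying the two ends of each original edge maps $H'$ into the medial graph, with distinct path edges going to distinct edges.
Hence $H'$ also has cutwidth $\Oh(\tau\log n)$.
Let $y=\Oh(n)$ and $c=\Oh(\tau\log^3n)$ be the threshold and the congestion in Proposition~\ref{prop:surface} for $H'$.

Write $\omega=\omega(n,\tau)$, and consider a graph of treewidth $w_0=\lceil n2^{C_0\omega}\rceil$, where $C_0$ is larger than all other constants.
Apply Lemma~\ref{lem:cc}, and take $\lambda$ as small as Propositions~\ref{prop:network} and~\ref{prop:thicken} allow.
Then $\log N=\Oh(C_0\log n)$ and $\log\lambda=\Oh(\log\tau+\sqrt{\log N})$.
Therefore $\lambda\leq N$ and $\log(\lambda\Theta^2)=\Oh(C_0^{3/4}\omega)$, so $w\geq\lambda\Theta^2y$.
The three propositions now show that $H'$ is a minor of $G$.
\end{proof}

\subsection{Finding a network}

The contraction of well-linked clusters used below follows Chekuri and Chuzhoy~\cite{CC13,CC16}.
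The grouping of terminals along trees is due to Chekuri, Khanna, and Shepherd~\cite{CKS}.

\begin{proof}[Proof of Proposition~\ref{prop:network}]
Let $s=\sqrt{\log N\log\lambda}$, $K=2^s$, and $h=\lceil2\log(3N)/s\rceil+1$.
Note that $K\geq\lambda\geq h$.
Choosing the constants in this order, put
\[
\alpha=\frac1{CK\log N},\quad\lambda'=C\lambda,\quad g=(\lambda')^3,\quad E=(\lambda/\alpha)^C,\quad\Delta=Eg^{h+1},\quad L_1=(\Delta/\alpha)^C.
\]
Let $L_i=g^{i-1}L_1$, $L=L_{h+1}$ and $D=EL$.
Since $h\log\lambda=\Oh(s)$, all these numbers and $1/\alpha$ are $2^{\Oh(s)}$.
So $\Theta$ exceeds any fixed power of them.

Write $X=X_1$.
For $B\subseteq V(G_1)$, let $\partial B$ be the set of edges of $G_1$ with exactly one end in $B$.
Call $B$ \emph{light} if $|B\cap X|\leq w/2$; in this case $|B\cap X|\leq|\partial B|$.
Call $B$ \emph{$\alpha$-well-linked} if, for every bipartition of $B$, the number of edges between the two parts is at least $\alpha$ times the smaller of their numbers of edges in $\partial B$.
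Repeatedly splitting along violating bipartitions, and charging the cut edges to the smaller side, gives the standard well-linked decomposition.
It partitions $B$ into $\alpha$-well-linked sets $S$ with $|\partial S|\leq|\partial B|$ and $\sum_S|\partial S|\leq(1+1/K)|\partial B|$.

Among the partitions of $V(G_1)$ into light $\alpha$-well-linked sets $S$ with $|\partial S|\leq D$, choose one minimizing $\sum_S|\partial S|$.
Its parts are the \emph{pieces}; they induce connected subgraphs.
Let $\Gamma$ be obtained by contracting the pieces and deleting loops.
We identify a set $B$ of pieces with its union.
Let $\vol(B)$ be its total degree in $\Gamma$, and let $e(B)$ be the number of edges it spans in $\Gamma$.
By minimality, $\vol(B)\leq(1+1/K)|\partial B|$ whenever $B$ is light and $|\partial B|\leq D$.
In particular,
\begin{equation}\label{eq:sse}
|\partial B|\geq\tfrac12\min\{D,\vol(B)\}\quad\text{for every light set $B$ of pieces.}
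\end{equation}

A piece is \emph{large} if its degree is at least $L$, and \emph{small} otherwise.
A set of pieces is an \emph{expander} if every bipartition $(B,B')$ of it is crossed by at least $\alpha\min\{\vol(B),\vol(B')\}$ edges.
A \emph{knot} is an expander that consists of small pieces and has volume at least $D$.
Fix a maximal family of disjoint knots; from now on, only these are called knots.

Let $U$ be a set of small pieces disjoint from the knots.
The same splitting argument partitions $U$ into expanders, with at most $\vol(U)/K$ edges between them.
Each part $B$ has volume less than $D$.
It is therefore light and satisfies $e(B)=(\vol(B)-|\partial B|)/2\leq\vol(B)/K$.
Hence
\begin{equation}\label{eq:sparse}
e(U)\leq2\vol(U)/K.
\end{equation}

\medskip\noindent
\textbf{Case 1: every light set $A$ of pieces containing all knots has $|\partial A|>w/100$.}
We prove~(b).
Let $\mu=C\lambda\log N$.
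A \emph{gadget} is the grid of a $(\mu+4\lambda)$-hub, with $2\lambda$ extra edges on $4\lambda$ of its roots that form two interlaced bands of width $\lambda$.
Its other $\mu$ roots are \emph{free}.
Let $F$ be obtained from a gadget by subdividing every edge twice.
Put
\[
z=C\alpha^{-2}\log N,\qquad p_0=Cz^2|E(F)|^2L,\qquad\beta=\alpha^2/6,\qquad a=4p_0/\beta.
\]
By the choice of $E$, we have $D\geq52a$.

\step{Linking knots to $X$.}
Add a vertex $o$ adjacent to all of $X$.
Call the resulting graph $G^+$, and let $\Gamma^+$ be obtained from it by contracting every knot and every remaining piece.
For a family $\mathcal A$ of knots, let $f(\mathcal A)$ be the maximum number of edge-disjoint paths from $\bigcup\mathcal A$ to $o$ in $G^+$.

Each piece is $(\alpha/3)$-well-linked in $G^+$, because its subsets are light.
Once the pieces are contracted, each knot is $(\alpha/2)$-well-linked.
Given a cut and disjoint $\alpha'$-well-linked sets, we can move each set to the side holding most of its boundary edges, and this multiplies the size of the cut by at most $1/\alpha'$.
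Thus $f(\mathcal A)$ is at least $\beta$ times the corresponding number of paths in $\Gamma^+$.

By~\eqref{eq:sse}, every knot is joined to $o$ by $D/2$ edge-disjoint paths in $\Gamma^+$.
So Lemma~\ref{lem:lau} gives $a$ edge-disjoint trees in $\Gamma^+$ containing all knots.
By the case assumption, $\Gamma^+$ also has $w/100$ edge-disjoint paths from the knots to $o$.
Put a mark at the start of each path.
For each tree, partition the marks into groups of between $a$ and $3a$ marks that lie on edge-disjoint subtrees.
Greedily choose $m\geq w/(300a^2)$ marks, no two in a common group.
In each tree, let every chosen mark spread one unit of flow evenly over its group, and continue the flow along the marked paths.
This flow has value $am$ and congestion at most $2$.
Hence the at most $m$ knots containing chosen marks form a family with $f\geq\beta am/2=2p_0m$.

Now choose $\mathcal A$ maximizing $f(\mathcal A)-p_0|\mathcal A|$, so that $f(\mathcal A)\geq p_0m$.
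Take $f(\mathcal A)$ edge-disjoint paths to $o$, each meeting $\bigcup\mathcal A$ only in its first vertex, and call them \emph{wires}.
Every knot of $\mathcal A$ starts at least $p_0$ wires, since otherwise dropping it would improve $\mathcal A$.
As $G$ is subcubic, the wires extend to internally disjoint paths of $G$ that end in distinct vertices of $X_2$.

\step{Finding gadgets.}
Consider a knot of $\mathcal A$ that starts $p\geq p_0$ wires.
We use a random embedding in the manner of~\cite{KL}.
Take the lazy random walk on the pieces of the knot, with every edge of $G^+$ that leaves the knot turned into a loop.
All degrees are less than $2L$, and the conductance is at least $\alpha/2$.
So every $z$-step transition probability is at least half of the stationary probability of its target.

To join two pieces, pick a third from the stationary distribution, and take $z$-step walks from both, conditioned to end there.
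Suppose that the two pieces are the starts of uniformly random wires.
An unconditioned walk from such a start is at a given piece at a given time with probability at most $2L/p$, and the conditioning at most doubles probabilities.
So the joining walk visits a given piece with probability $\Oh(zL/p)$.
Two independent joining walks therefore meet with probability $\Oh(z^2L/p)$.

Take $\lfloor p/p_0\rfloor$ copies of $F$.
Map their vertices to independent random wires and their edges to joining walks.
Edges with no common end receive independent walks.
Discard a copy if one of its edges and some edge with no common end receive walks that meet.
Each copy survives with probability at least $1/2$.
The survivors give disjoint models of the gadget, in which the branch set of a vertex is the union of the walks of its incident edges in $F$.
Each free root is the start of its own wire.
Over all of $\mathcal A$ we obtain at least $f(\mathcal A)/(4p_0)\geq m/4\geq w/\Theta$ gadgets.

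\step{Joining the gadgets.}
For each gadget, add to $G_2$ a terminal adjacent to the ends of its $\mu$ wires.
Any two terminals are joined by $\mu$ edge-disjoint paths.
Lemma~\ref{lem:lau} gives $\lambda\lceil\log N\rceil$ edge-disjoint trees containing all terminals.

For any even set $T$ of terminals, each tree has a subgraph whose vertices of odd degree are those of $T$.
As non-terminals have degree at most $3$, this subgraph is a union of internally disjoint paths between terminals.
Suppose that some such paths have already been chosen.
Let $T$ contain one terminal from each of their components, omitting one component if the number is odd.
Then a fresh tree halves the number of components, up to rounding.
So every $\lceil\log N\rceil$ trees give a connected graph on the terminals, and all the trees together give a $\lambda$-edge-connected one.
Let $M$ have these paths as thin edges, and two interlaced thick loops at each gadget.
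This proves~(b).

\medskip\noindent
\textbf{Case 2: some light set $A$ of pieces contains all knots and has $|\partial A|\leq w/100$.}
We prove~(a).
Choose $A$ with $|\partial A|$ minimum, and let $\Gamma'=\Gamma-A$.
We write $\partial'$ and $\vol'$ for boundary and volume in $\Gamma'$.

If $B\subseteq V(\Gamma')$ and $|B\cap X|\leq w/4$, then $A\cup B$ is light, so minimality gives $|\partial'B|\geq|\partial B|/2$.
In particular, every piece keeps at least half of its degree.
If both sides of a cut of $\Gamma'$ contain more than $w/4$ vertices of $X$, then the cut has at least $w/4-w/100$ edges.
With~\eqref{eq:sse}, it follows that every cut of $\Gamma'$ separating two large pieces has at least $L/4$ edges.

\step{Layers and nodes.}
Let $U_1$ be the set of small pieces of $\Gamma'$.
Let $U_{i+1}$ consist of the pieces of $U_i$ that send more than half of their edges in $\Gamma'$ to $U_i$.
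By~\eqref{eq:sparse}, we have $\vol'(U_{i+1})\leq4e(U_i)\leq16\vol'(U_i)/K$, so $U_{h+1}=\varnothing$.
Let \emph{layer} $i\geq1$ be $U_i\setminus U_{i+1}$, and let layer $0$ consist of the large pieces.
At least half of the edges at a small piece go \emph{down}, that is, to a lower layer.

The \emph{nodes} are the large pieces and, for each $i\geq1$, the pieces of layer $i$ whose degree in $\Gamma'$ is at least $L_i$.
Let $q=7\Delta/\alpha$.
Partition each node $S$ into vertex-disjoint trees, each incident with between $q$ and $4q$ edges of $\partial S$.
These trees, and the pieces that are not nodes, are the \emph{resources}.

A \emph{descent} from a piece follows uniformly random down edges until it is at a node.
Let $\rho=4\lambda'/L$.
We perform the following independent \emph{trials}.
\begin{itemize}
\item For each edge $uv$ of $\Gamma'$, with probability $\rho$, form a walk from $uv$ and independent descents from $u$ and from $v$.
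\item For each node in a layer $i\geq1$, and $\lambda'$ times, take a random down edge followed by a descent.
\end{itemize}
Each resulting walk joins two nodes.
It uses at most $2h+2$ resources, namely its inner pieces and the trees incident with its first and last edges.

At a small piece, there are at least as many down edges as other edges.
By induction along the layers, the expected number of uses of an edge is at most $(2h+1)\rho$ for trials of the first kind.
It is at most $2\lambda'/L_i$ for trials starting in layer $i$, and the inner pieces of these trials lie in layers below $i$.
Thus the expected number of uses is $\Oh(h\lambda'/g)$ for a piece that is not a node, and $\Oh(qh\lambda'/L_1)$ for a tree.
Both numbers are at most $\eta\coloneqq1/(100(2h+2))$.
The expected number of walks ending at a node is $\Oh(Dh\lambda'/L_1)\leq\Delta/6$.

Run the trials in some order, and keep a walk if its ends are distinct and it uses no resource used by an earlier trial.
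Let $M$ be the graph on the nodes whose edges are the kept walks.

\step{Cuts of $M$.}
Fix a bipartition of the nodes, and let $x$ be the expected number of trials that cross it.
Let $p(S)$ be the probability that a descent from $S$ ends on the first side.
Then
\begin{equation}\label{eq:cut}
x\geq\rho\sum_{uv\in E(\Gamma')}\big(p(u)(1-p(v))+p(v)(1-p(u))\big)\geq\rho\sum_{uv\in E(\Gamma')}|p(u)-p(v)|.
\end{equation}
If both sides contain large pieces, then averaging over the level sets of $p$ gives $x\geq\rho L/4=\lambda'$.
If one side contains no large piece, then all $\lambda'$ trials from a lowest node on that side cross.
So $x\geq\lambda'$ in all cases.

For a resource $r$, let $x_r\leq\eta$ be the expected number of crossing trials that use $r$.
Let $Y$ be the sum, over all trials, of the values $x_r$ of the resources they use.
This is a sum of independent variables in $[0,1]$, with mean at most $\eta(2h+2)x=x/100$.
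So $Y\leq x/2$ except with probability $e^{-\Omega(x)}$.
For each trial, consider its probability of being kept and crossing, conditioned on the earlier trials.
These probabilities sum to at least $x-Y$.
By the martingale form of Chernoff's bound, at least $x/4$ edges of $M$ cross, except with probability $\Oh(e^{-\Omega(x)})$.

Apply Lemma~\ref{lem:karger} to the graph of expected values, and Chernoff's bound to the degrees.
We may then fix an outcome in which every cut of $M$ has at least $x/4\geq\lambda$ edges and all degrees are at most $\Delta$.

Suppose that an ordering $v_1,v_2,\ldots$ of the nodes has width at most $\rho w/1000$ in $M$.
Define $p_i$ as above for the first $i$ nodes, and let $B_i=\{S:p_i(S)>1/2\}$.
These sets increase from $\varnothing$ to $V(\Gamma')$.
An edge of $\partial'B_i$ contributes at least $1/2$ to the first sum in~\eqref{eq:cut}, so $|\partial'B_i|\leq w/125$.
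The set $U=B_i\setminus(B_{i-1}\cup\{v_i\})$ consists of small pieces and has $|\partial'U|\leq2w/125+D$.
By~\eqref{eq:sparse}, we get $|U\cap X|\leq\vol(U)\leq4|\partial'U|$.
So each step adds fewer than $w/4$ vertices of $X$, and some $B_i$ contains between $w/4$ and $w/2$ of them.
But then $|\partial'B_i|\geq w/4-w/100$, a contradiction.
Hence $M$ has cutwidth at least $\rho w/1000\geq w/\Theta$.

\step{Hubs.}
Let $S$ be a node.
Every separation of $G_1[S]$ of order $j$ has a side incident with at most $6j/\alpha$ edges of $\partial S$.
These sides define a tangle of order $\alpha|\partial S|/20\geq\alpha L_1/20$.
Let $Z$ be the set of ends in $S$ of the kept walks.
Its at most $\Delta$ vertices lie in distinct trees.
If a separation of order $j<|Z|$ has $Z$ on one side, then that side contains a whole tree.
It is thus incident with at least $q>6j/\alpha$ edges of $\partial S$, and is not the small side.
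By Lemma~\ref{lem:hub}, $G_1[S]$ contains a hub with root set $Z$.

The kept walks have no inner piece in common, so they give disjoint paths between these hubs.
Therefore $G$ realizes $M$, with the rotations given by the hubs and with all edges thin.
\end{proof}

\subsection{Thickening the network}

Let $g=2\lceil\log N\rceil+4$.
A \emph{$k$-witness} for an edge $uv$ of a loopless graph is a set of $k$ distinct, internally disjoint $u$--$v$ paths, each of length at most $g$.
The next proof is the sampling argument of Bodwin and Patel~\cite{BP}.

\begin{lemma}\label{lem:witness}
A loopless graph on $n\leq2N$ vertices in which no edge has a $k$-witness has at most $8k^2gn$ edges.
\end{lemma}

\begin{proof}
All edge multiplicities are less than $k$.
For adjacent $u$ and $v$, take a maximal family of internally disjoint $u$--$v$ paths with lengths in $[2,g]$.
Its inner vertices form a set $B_{uv}$ of size at most $kg$ that meets every such path.
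Sample each vertex with probability $\pi=1/(2kg)$.
Keep the pair $uv$ if $u$ and $v$ are sampled and no vertex of $B_{uv}$ is; this has probability at least $\pi^2/2$.
The kept pairs form a graph of girth greater than $g$, so they number at most twice the sampled vertices.
Taking expectations shows that there are at most $4n/\pi=8kgn$ adjacent pairs.
\end{proof}

Given a number $W$, we give thick edges weight $W$ and thin edges weight $1$.
For a mixed ribbon graph $R$, let $\phi(R)$ be the number of faces of $R^\circ$ that contain exactly one foot of some thin edge.
The next lemma describes one \emph{round} of thickening.
As in~\cite{BBR}, bundles of paths are put in order using the Erd\H{o}s--Szekeres theorem.

\begin{lemma}\label{lem:round}
Let $b,\ell\geq1$, $q\geq8b^4g$ and $W\geq(2b\ell g)^C$.
Let $R$ be a mixed ribbon graph with a set $J$ of at most $N$ thin edges, such that $G$ realizes $R[3b]$.
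Let $\mathcal V$ be a partition of $V(R)$ into at most $N$ classes, such that every cut splitting no class has weight at least $W^6$.
Put $m=3q(|J|/\ell+\phi(R))$.

Then, by deleting thin edges and adding thick edges, we can obtain a mixed ribbon graph $R'$ such that $G$ realizes $R'[b]$, no degree in $R'[b]$ exceeds the corresponding degree in $R[3b]$, and:
\begin{enumerate}
\item[(i)] every cut splitting no class keeps at least $1/8$ of its weight;
\item[(ii)] $R'$ has at most $m$ thin edges;
\item[(iii)] if a set $J_0\subseteq J$ with $|J_0|\geq\max\{2m,W^6\}$ is specified, each of whose edges joins two different faces of $R^\circ$, then at least $|J_0|/(8W)$ of its edges are replaced by thick edges joining the same two faces.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover the feet by disjoint arcs of the faces of $R^\circ$ that start and end at feet, called \emph{intervals}.
A face with fewer than $\ell$ feet gets a single interval.
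On the other faces, each interval contains between $\ell$ and $2\ell$ feet.
Delete the thin edges with both feet in the same interval.
The remaining thin edges form a loopless graph on the intervals, with at most $2|J|/\ell+\phi(R)$ non-isolated vertices.

A $b^2$-witness in this graph uses at most $u=2b^2g$ intervals.
Let $\Lambda=2\ell^2u$.
Choose a maximal set of \emph{good} edges, each with a $b^2$-witness, such that no interval is used by more than $\Lambda$ of these witnesses.
Call the other edges \emph{bad}.
At most $|J|u/\Lambda$ intervals are used $\Lambda$ times, and they are incident with at most $|J|/\ell$ edges.
By maximality, Lemma~\ref{lem:witness} applies to the graph of bad edges on the other intervals.
So there are at most $m$ bad edges.

Select each good edge independently with probability $1/W$.
\emph{Accept} a selected edge if its witness shares no interval with the witness of another selected edge.
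A bad edge \emph{survives} if neither of its intervals is used by the witness of a selected edge.
A good edge is accepted with probability at least $1/(2W)$, and a bad edge survives with probability at least $1/2$.
Each of these events depends on at most $W$ selections, and each selection affects at most $W$ events.

The thin edges of $R'$ are the surviving ones, which gives~(ii).
For each accepted edge, joining intervals $I$ and $I'$, we add a thick edge between the starts of $I$ and $I'$, constructed as follows.
Of the $3b$ bands of each old thick edge, keep the middle $b$ for the edge itself.
The outer bands provide $b$ parallel lanes along every interval.
By the Erd\H{o}s--Szekeres theorem, some $b$ paths of the witness meet $I$ and $I'$ in equal or in opposite orders.
Turn each of them into a curve.
The curve starts at the first disc of $I$, runs in a lane to its foot, follows its thin edges, and finally runs in a lane to the first disc of $I'$.
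Along each inner interval of its path, the curve uses one lane.
Along $I$ and $I'$, curves with earlier feet use lanes closer to the boundary.

These $b$ curves are disjoint and form a band, possibly twisted.
Accepted witnesses share no interval with each other or with a surviving edge.
So all the new bands and the surviving edges fit in $R[3b]$ simultaneously, using every band at most once.
Each new curve leaves its end discs through bands of $R[3b]$, so degrees do not increase.
Thus $G$ realizes $R'[b]$.

For~(i), consider a cut of weight $x$ containing $a$ thick edges.
If $aW\geq x/4$, there is nothing to prove.
Otherwise, at most $2a$ intervals visit both sides of the cut, since each such interval runs along a side of one of these edges.
These intervals contain at most $4a\ell\leq x/4$ feet.
So at least $x/2$ thin edges join intervals that lie entirely on opposite sides.
Each contributes at least $1/2$ in expectation to the new weight of the cut, either by surviving or by being accepted.
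By Chernoff's bound for variables with limited dependence~\cite{Jan}, the new weight is less than $x/8$ with probability $e^{-\Omega(x/W^4)}$.
By Lemma~\ref{lem:karger}, (i) holds with probability at least $9/10$.

At least half of the edges of $J_0$ are good, so the same inequality gives~(iii) with probability at least $9/10$.
\end{proof}

We also need to \emph{merge} prescribed faces within the components of $R^\circ$.
A spanning tree of a component forms a disc whose boundary meets every face of that component.
On this boundary, choose one point of each prescribed face, lying on a vertex disc and away from the feet.
Consecutive points can be joined by disjoint arcs running just inside the boundary.
Cut the surface along these arcs, omitting at least one.
This merges each run of consecutive faces into a single face, and preserves the components and the Euler genus.
Discs are cut into discs, and each band is cut into at most three thick bands.
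So if $G$ realizes $R[3b]$, then it realizes $R'[b]$ for the resulting mixed ribbon graph $R'$.

\begin{proof}[Proof of Proposition~\ref{prop:thicken}]
Put
\[
K=2^{\sqrt{\log N}},\quad h=\lceil\sqrt{\log N}\rceil+1,\quad b_0=3^{2h+3}c,\quad q=8b_0^4g,\quad\ell_1=6qK,\quad\ell_2=72q\ell_1,
\]
and $W=(2b_0\ell_2g)^C$.
By assumption, $\lambda\geq8^{2h+1}W^9$.
We start with $R=M$ and width $b_0$, and perform at most $2h+1$ rounds and two merges.
Hence the width stays at least $c$, and all cuts under consideration keep weight at least $W^6$.
Let $J$ denote the current set of thin edges.
If $\phi(R)\leq|J|/\ell_1$, then a round with $\ell=\ell_1$ divides $|J|$ by at least $K$.
Note that $K^h>N$.

Suppose first that outcome~(a) holds.
While $|J|>W^7y$ and $\phi(R)\leq|J|/\ell_1$, perform such a round, with $\mathcal V$ the partition into singletons.
This takes at most $h$ rounds.

If we reach $|J|\leq W^7y$, then $R^\circ$ has cutwidth at least $(8^{-h}\lambda\Theta y-W^7y)/W$ and maximum degree at most $\Theta$.
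Some component of $R^\circ$ therefore has treewidth at least $y$, and we are done.

Otherwise we reach $|J|>W^7y$ and $\phi(R)>|J|/\ell_1$.
For each of the $\phi(R)$ faces, choose a thin edge that joins it to another face.
A random $2$-colouring shows that the faces can be coloured red and blue so that at least $\phi(R)/4$ red faces have their chosen edge going to a blue face.
Recolour all other faces blue.
The chosen edges of the red faces form a set $J_0$ with $|J_0|\geq|J|/(4\ell_1)$.

The number $\kappa$ of components of $R^\circ$ is at most $2|J|/W^6$, by the bound on cuts.
In each component, merge the red faces in groups of $\ell_2$, with at most one smaller group, and then merge all blue faces into one.
At most $|J|/\ell_2+2\kappa\leq2|J|/\ell_2$ faces remain.
Perform a round with $\ell=\ell_2$, with the set $J_0$, and with $\mathcal V$ the partition into components of $R^\circ$.
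This is allowed, since $2m\leq18q|J|/\ell_2\leq|J_0|$.

At least $|J_0|/(8W\ell_2)\geq|J|/W^2$ distinct red faces receive a new thick edge going to a blue face.
Add one such edge for each of these faces, one at a time.
Each joins two different faces, so it either joins two components or raises the Euler genus by $2$.
The thick part now has Euler genus at least $2(|J|/W^2-\kappa)\geq y$.

It remains to treat the situation in which $\eg(R^\circ)\geq y$, which includes outcome~(b).
While $R^\circ$ is disconnected, delete thick edges that border two different faces, until each component has one face.
Then $\phi(R)\leq2|J|/W^6\leq|J|/\ell_1$.
Perform a round with $\ell=\ell_1$ and with $\mathcal V$ the partition into components.
The Euler genus never decreases, and each round divides $|J|$ by at least $K$.
Since $|J|\geq W^6$ as long as $R^\circ$ is disconnected, $R^\circ$ is connected after at most $h$ rounds.
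\end{proof}

\subsection{Drawing on a surface}

Throughout this subsection, $H$, $n$ and $c$ are as in Proposition~\ref{prop:surface}.
We first use the handles of a surface without regard to their widths.

\begin{lemma}\label{lem:handles}
Let $\gamma\geq1$.
Every connected ribbon graph $Q$ with $\eg(Q)\geq\gamma$ carries $H$ with congestion $\Oh\big(c+cn\log(2\gamma)/\gamma\big)$.
\end{lemma}

\begin{proof}
If $\gamma\leq C$, draw $H$ inside one disc.
Otherwise, delete edges until $Q$ is connected, has one face, and has Euler genus $\gamma$ or $\gamma+1$.
Remove leaves, suppress vertices of degree $2$, and split vertices of larger degree.
At the cost of constant congestion, we may thus assume that $Q$ is cubic.
It has at most $3\gamma$ edges, by Euler's formula.

Consider a subgraph of $Q$ with Euler genus at least $\gamma/2$.
By growing balls, we can delete at most $\gamma/8$ of its edges so that every component has radius $\Oh(\log\gamma)$.
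Some component still has positive Euler genus.
After contracting a breadth-first search tree in it, we see a twisted loop or two interlaced untwisted loops.
Hence the subgraph contains a \emph{block}, meaning a connected subgraph with one face, Euler genus $1$ or $2$, and $\Oh(\log\gamma)$ edges.
Deleting the vertices of a block lowers the Euler genus by $\Oh(\log\gamma)$.
So $Q$ has $m=\Omega(\gamma/\log\gamma)$ disjoint blocks.

Join the blocks by bridges into a connected subgraph, which again has one face.
Run a strip along this face, and attach each block to the strip at one of its corners.
This shows that $Q$ carries, with constant congestion, a path in which each of $m$ vertices bears a twisted loop or two interlaced loops.

Three consecutive blocks, together with their part of the strip, form a surface with one boundary component and Euler genus at least $3$.
By the classification of surfaces, it has a handle.
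So four parallel bunches of curves can pass through it, untwisted, with the two middle bunches exchanged.
Only finitely many ribbon graphs arise here, so this costs constant congestion.
We have obtained a strip with $m'=\lfloor m/3\rfloor$ successive \emph{switches}.
Each can exchange two adjacent bunches of curves, or do nothing.

Take an ordering of $H$ of width at most $c$, and cut it into $\sigma$ segments of at most $r=\lceil(2c+1)n/m'\rceil$ vertices, with $\sigma-1<n/r$.
Draw the subgraphs induced by the segments side by side in a horizontal strip, using straight edges, no crossings, and distinct horizontal coordinates for the vertices.
At most $c(\sigma-1)$ edges join different segments.
Such an edge leaves its left end, climbs vertically to one of $2c$ lanes at the top, and descends vertically just before its right end.
Each climb or descent exchanges one curve with an adjacent bunch, so it takes one switch.
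We also leave one idle switch between consecutive segments.
This uses at most $(2c+1)(\sigma-1)\leq m'$ switches.
At most $r$ vertices lie between consecutive switches, and $\Oh(r+c)$ curves pass any position.
The congestion is therefore $\Oh(r+c)$.
\end{proof}

The next lemma exploits wide handles.
It uses a shortest cut graph, as studied in~\cite{EH}, and ends with a routing argument of the kind given in~\cite{GM6}.
For a connected ribbon graph $R$, let $R^*$ be its dual graph in the closed surface $\Sigma$ obtained by capping the faces.

\begin{lemma}\label{lem:wide}
Let $r\geq1$ be an integer.
Let $R$ be a connected ribbon graph with $\eg(R)=\gamma\geq1$, such that every non-contractible cycle of $R^*$ has length at least $3r$.
Then either
\begin{enumerate}
\item[(i)] deleting some at most $18\gamma r$ edges leaves only components of Euler genus at most $\gamma/2$, or
\item[(ii)] $R$ carries $H$ with congestion $\Oh\big(c+cn\log(2\gamma)/(\gamma r)\big)$.
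\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a subgraph of $R^*$ with as few edges as possible such that $\Sigma\setminus Y$ is an open disc.
It has minimum degree at least $2$ and cycle rank $\gamma$.
So it consists of at most $3\gamma$ \emph{threads}, which are paths or cycles whose inner vertices have degree $2$ in $Y$.
Cutting along $Y$ turns $\Sigma$ into a closed disc $\Pi$, and $R^*$ into a graph $\Pi^*$.
Each thread has two \emph{sides} on the boundary of $\Pi$.

A \emph{chord} is a path of $\Pi^*$ that joins two boundary vertices and is otherwise disjoint from the boundary.
Its ends split the boundary into two arcs.
We have:
\begin{equation}\label{eq:exchange}
\parbox{0.85\textwidth}{if the two sides of a subpath $T$ of a thread lie on different arcs of a chord $P$, then $T$ is no longer than $P$.}
\end{equation}
Indeed, adding $P$ to $Y$ creates two discs, and removing the interior of $T$ merges them into one.

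For each thread of length at least $5r$, its \emph{core} is obtained by removing $2r$ edges at each end.
Call a chord \emph{short} if its length is less than $r$.
We claim that:
\begin{equation}\label{eq:short}
\parbox{0.85\textwidth}{if a short chord $P$ has an end $x$ at a core vertex on a side $\sigma$, then its other end $x'$ lies on $\sigma$, and the subpath of $\sigma$ between them is no longer than $P$.}
\end{equation}
If $x'$ lies on $\sigma$, this follows from~\eqref{eq:exchange}.
Suppose that it does not, and let $T^-$ and $T^+$ be the subpaths of the thread of length $2r$ before and after $x$.
Their sides on $\sigma$ lie on different arcs.
By~\eqref{eq:exchange}, $x'$ must be an inner vertex of the other side of $T^-\cup T^+$.
Then $P$ and a part of the thread form a cycle of $R^*$ of length less than $3r$.
After a small perturbation, this cycle crosses $Y$ exactly once.
If it bounded a disc, that disc would contain a leaf or a cycle of $Y$, and both are impossible.
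So the cycle is non-contractible, a contradiction.
This proves~\eqref{eq:short}.

Now consider a short chord with no end at a core vertex.
By~\eqref{eq:exchange}, both sides of any core lie on the same arc, so the chord defines a bipartition of the cores.
Call two cores \emph{equivalent} if no such chord separates them.
Some at most $3\gamma$ of these chords separate all inequivalent pairs.
Delete the edges of $R$ that are dual to these chords, or to edges of $Y$ outside the cores.
This removes at most $3\gamma r+15\gamma r$ edges.

For an equivalence class, let $Q$ be the one-vertex ribbon graph formed by $\Pi$ and one band across each core of the class.
After the deletion, each component of $R$ crosses the cores of at most one class, so it embeds in the corresponding $Q$.
Thus~(i) holds unless $\eg(Q)>\gamma/2$ for some class.
Fix such a class.

Replace the vertex of $Q$ by a path with one vertex for each band end, with all bands attached on the same side of the path.
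This does not change the surface.
By Lemma~\ref{lem:handles}, the resulting subcubic ribbon graph carries $H$ with congestion $\kappa=\Oh(c+cn\log(2\gamma)/\gamma)$.

A band of $Q$ and its two end discs form a disc, in which $H$ has $\Oh(\kappa)$ vertices and arcs.
Inside this disc, connect the vertices of $H$ to the core by a forest that crosses each arc $\Oh(1)$ times, and reroute the core around this forest.
After an isotopy, we may thus assume that all vertices of $H$ lie on cores of the class, and that each of these cores meets $H$ in $\Oh(\kappa)$ points.
Spread these points, in order, over the edges of the core, with $\Oh(1+\kappa/r)$ points on each edge.

Cutting along the cores turns $H$ into a family of disjoint arcs in $\Pi$.
Any two boundary points of $\Pi$ are separated by $\Oh(\kappa)$ of these arcs, because both can reach the free side of the path by crossing $\Oh(\kappa)$ arcs.
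Let $\mathcal T$ be the tree whose vertices are the regions of $\Pi$ and whose edges are the arcs.
Map each boundary vertex of $\Pi^*$ to its region.

We claim that this map is $\kappa'$-Lipschitz for the metric of $\Pi^*$, for some integer $\kappa'=\Oh(1+\kappa/r)$.
It suffices to check boundary edges and chords.
For boundary edges, the claim follows from the spreading.
For chords of length at least $r$, it follows from the bound $\Oh(\kappa)$.
For short chords with an end at a core vertex, it follows from~\eqref{eq:short}.
Any other short chord has all cores of the class on one of its arcs, so its ends lie in the same region.

Balls in a tree have the Helly property.
Hence the map extends, one vertex at a time, to a $\kappa'$-Lipschitz map from $V(\Pi^*)$ to $V(\mathcal T)$.
Associate with each inner edge of $\Pi^*$ the path of $\mathcal T$ between the images of its ends.
Associate with each boundary edge the walk in $\mathcal T$ given by the ends of arcs lying on it.
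In the corresponding band or half-band of $R$, draw one lane for each edge of this path or walk, in order, and label the lane with that edge.

Around a vertex of $R$, the labels form a closed walk in a tree.
By cancelling backtracks, we can join lanes with equal labels in pairs, without crossings.
Each label occurs exactly twice on the boundary of $\Pi$.
So, after discarding closed curves, we have disjoint arcs in $R$ with the same ends as the original arcs.
Glue along the cores, and slide each vertex of $H$ from its band into an adjacent disc.
This draws $H$ in $R$ with congestion $\Oh(\kappa')$, which gives~(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
Let $y=Cn$.
If $\eg(R)\geq y/(100\log y)$, we are done by Lemma~\ref{lem:handles}.
So assume that the Euler genus is smaller, and hence that $\tw(R)\geq y$.
We delete edges in phases, always keeping a component of largest treewidth.

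Consider a phase that starts with Euler genus $\gamma\geq1$, and let $r=\lfloor y/(100\gamma\log y)\rfloor\geq1$.
While the Euler genus exceeds $\gamma/2$ and the dual has a non-contractible cycle of length less than $3r$, delete the edges dual to that cycle.
Each such deletion lowers the Euler genus, so at most $3\gamma r$ edges are deleted.
If the Euler genus still exceeds $\gamma/2$, apply Lemma~\ref{lem:wide}.
Its second outcome gives congestion $\Oh(c\log^2n)$, since $\gamma r=\Omega(y/\log y)$, and then we are done.
In its first outcome, we delete at most $18\gamma r$ further edges.

Each phase at least halves the Euler genus and deletes at most $21\gamma r\leq y/(4\log y)$ edges.
After at most $1+\log y$ phases we reach a planar subgraph of treewidth at least $y/2$.
A planar graph of treewidth at least $6a$ has an $a\times a$ grid minor, and $H$ is a minor of a grid of side $\Oh(n)$~\cite{RST}.
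So $H$ is a minor of $R$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.
Theorem~\ref{thm:ep} follows from it by the separator recursion of Fomin, Saurabh, and Thilikos~\cite{FST}.

\begin{proof}[Proof of Theorem~\ref{thm:ep}]
Let $\Phi=2^{C\omega(tk,\tau)}$, with $C$ as in Theorem~\ref{thm:main}.
For a graph $G$, let $\nu(G)$ be the maximum number of vertex-disjoint subgraphs with an $H$ minor, and suppose that $1\leq\nu=\nu(G)<k$.
Applying Theorem~\ref{thm:main} to $\nu+1$ disjoint copies of $H$ gives a tree decomposition of $G$ with bags of size $\Oh(\nu t\Phi)$.

For each edge of the decomposition tree, delete the intersection of its two bags.
At most one of the two sides then has more than $\nu/2$ disjoint $H$ minors; if one does, orient the edge towards it.
A node with no outgoing edge has a bag $B$ such that every component $G'$ of $G-B$ satisfies $\nu(G')\leq\nu/2$.
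Moreover, these values $\nu(G')$ sum to at most $\nu$.

Delete $B$, and recurse on the components that have an $H$ minor.
Since $H$ is connected, this destroys all $H$ minors.
The recursion has at most $1+\log k$ levels, and each level deletes $\Oh(kt\Phi)$ vertices.
The factor $\Oh(1+\log k)$ is absorbed by increasing $C$.
\end{proof}

\end{document}
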